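\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{cited}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Jac}{Jac}

\title{Wild dynamical degrees of automorphisms of the affine $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, we show that some dynamical degrees of automorphisms of $\A^3$, for instance $23+2\sqrt{119}$, are attained by no tame automorphism. Among the quadratic integers with a smaller positive conjugate, this is the typical case: a positive proportion of these numbers are dynamical degrees of automorphisms of $\A^3$, while tame automorphisms only reach a subset of density zero. We also give an automorphism of $\A^3$ no iterate of which is birationally conjugate to a tame automorphism.
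\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The results}
Let $\kk$ be a field of characteristic zero. An automorphism of $\A^3=\A^3_\kk$ is \emph{tame} if it is a composition of affine and triangular automorphisms, and \emph{wild} otherwise. The \emph{dynamical degree} of $f\in\Aut(\A^3)$ is
\[
\lambda(f)=\lim_{r\to\infty}\deg(f^r)^{1/r}.
\]
It only depends on the conjugacy class of $f$ in the Cremona group $\Bir(\A^3)$.

In dimension two, dynamical degrees of automorphisms are integers \cite{FM}. In dimension three, they were listed by Maegawa \cite{Ma} for automorphisms of degree $2$, and by Blanc and van Santen for automorphisms of degree $3$ \cite{BvS1} and for affine-triangular automorphisms \cite{BvS2}. The affine-triangular ones give every quadratic weak Perron number with a negative conjugate, and none with a positive conjugate \cite[Theorem 2]{BvS2}. A positive conjugate can nevertheless occur, since $(3+\sqrt5)/2$ appears in degree $3$ \cite[Theorem 2]{BvS1}. For arbitrary $f\in\Aut(\A^3)$, Dang and Favre \cite{DF} proved that $\lambda(f)$ is algebraic; see also \cite{AX} for other affine varieties.

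The automorphisms in the above lists are all tame. Wild automorphisms exist, by the theorem of Shestakov and Umirbaev \cite{SU}, but this does not say that they have new dynamics. Nagata's automorphism, for example, is conjugate in $\Bir(\A^3)$ to $(x,y+xz,z)$. We prove that wild automorphisms do have new dynamical degrees, and that they account for almost all the quadratic ones with a positive conjugate.

By a \emph{quadratic integer} we mean a real algebraic integer $\lambda$ of degree exactly two. We write $\lambda'$ for its conjugate, so that its trace is $\lambda+\lambda'$ and its norm is $\lambda\lambda'$. Let $\mathcal Q(X)$ be the set of quadratic integers with $0<\lambda'<\lambda\le X$. It has at most $2X^3$ elements.

\begin{theorem}\label{Thm:Main}
There are $c_1,c_2>0$ such that the following hold for all large $X$.
\begin{enumerate}
\item At least $c_1X^3$ elements of $\mathcal Q(X)$ are the dynamical degree of an automorphism of $\A^3$, and of no tame automorphism of $\A^3$.
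\item At most $c_2X^3/(\log X)^{0.08}$ elements of $\mathcal Q(X)$ are the dynamical degree of a tame automorphism of $\A^3$.
\end{enumerate}
\end{theorem}

The automorphisms are explicit and defined over $\ZZ$. Take positive integers $n,a,b,c,e$ with
\begin{equation}\label{eq:param}
b<n,\qquad c\ge n+2,\qquad a\le (n-b)c .
\end{equation}
Put $\Delta=xz-y^n$ and
\begin{align*}
u&=\Big(x,\ y+x\Delta,\ \frac{\Delta+(y+x\Delta)^n}{x}\Big), & \sigma&=(x,\ y,\ z+x^{a-1}y^b),\\
v&=\Big(\frac{\Delta+(y+z\Delta)^n}{z},\ y+z\Delta,\ z\Big), & \tau&=(y,\ z,\ x+y^{c-2}z^e).
\end{align*}
The maps $u$ and $v$ are polynomial automorphisms that preserve $\Delta$. For $n=2$ they are forms of Nagata's automorphism.

\begin{theorem}\label{Thm:Family}
The dynamical degree of $\tau\circ v\circ\sigma\circ u$ is the larger root of $t^2-Tt+N$, where
\[
T=a-1+en+c(n+b)\qquad\text{and}\qquad N=e(an+b).
\]
\end{theorem}

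Many of these numbers violate the following arithmetic condition.

\begin{theorem}\label{Thm:Tame}
Suppose that the dynamical degree $\lambda$ of a tame automorphism of $\A^3$ is a quadratic integer of norm $N>0$. Then $N$ is a product of two positive integers that are both at most $\lambda$.
\end{theorem}

For instance, $(n,a,b,c,e)=(4,13,1,6,1)$ gives $T=46$ and $N=53$. The resulting automorphism $f_0$ has dynamical degree
\[
\lambda(f_0)=23+2\sqrt{119}=44.8\ldots
\]
As $53$ is prime, no tame automorphism has this dynamical degree. Theorem~\ref{Thm:Tame} says nothing about $f_0^2$, for which the norm is $53\cdot 53$. A finer argument handles all iterates.

\begin{theorem}\label{Thm:Bir}
Let $f\in\Aut(\A^3)$ be such that $\lambda(f)$ is a quadratic integer whose norm is a prime $p>\lambda(f)$ and whose trace is not $p$, for example $f=f_0$. Then no $f^m$ with $m\neq0$ is conjugate in $\Bir(\A^3)$ to a tame automorphism.
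\end{theorem}

We do not determine the whole set of dynamical degrees of $\Aut(\A^3)$. Theorem~\ref{Thm:Main} shows that this set cannot be found by studying tame automorphisms.

\subsection{Outline of the article}
In Section~\ref{Sec:Family} we prove Theorem~\ref{Thm:Family}, using weighted degrees as in \cite{BvS2}, and we count the numbers that it produces.

Section~\ref{Sec:Leading} contains no dynamics. Its main result is a factorisation of the exponent matrix of two leading monomials of a tame automorphism (Corollary~\ref{Cor:Factor}). It relies on Kuroda's version \cite{Ku} of the Shestakov--Umirbaev theory, and on the technique of passing to the leading part of a locally nilpotent derivation, as in \cite{DHM}.

In Section~\ref{Sec:Dyn} we show that a tame automorphism whose dynamical degree is a quadratic integer with conjugate greater than $1$ is governed, in suitable tame coordinates, by such a matrix (Proposition~\ref{Prop:Normal} and Corollary~\ref{Cor:Nonres}). Here we use an invariant valuation, an idea of Favre and Jonsson \cite{FJ} which Dang and Favre \cite{DF} extended to higher dimensions. Theorems~\ref{Thm:Main}, \ref{Thm:Tame} and~\ref{Thm:Bir} are proven at the end of that section.

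\subsection{Conventions}
Extension of scalars preserves dynamical degrees, tameness and conjugacy, so we assume that $\kk$ is algebraically closed. We write $R=\kk[x,y,z]$ and $\NN=\{0,1,\dots\}$. Real numbers are \emph{independent} if they are linearly independent over $\QQ$. Monomials may have any non-zero coefficient.

A \emph{coordinate system} is the triple $F=(F_1,F_2,F_3)$ of components of an automorphism, and it is \emph{tame} if the automorphism is. Any two tame coordinate systems are joined by a sequence of moves that change one component.

A \emph{degree function} is a map $\delta\colon R\to\RR\cup\{-\infty\}$ such that $-\delta$ extends to a real valuation of $\kk(x,y,z)$ that is trivial on $\kk$. It is \emph{positive} if $\delta>0$ on $R\setminus\kk$. We write $\delta(F)=\delta(F_1)+\delta(F_2)+\delta(F_3)$.

A degree function $\mu$ is \emph{monomial in} a coordinate system $G$ if it is the weighted degree for some positive weights of $G_1,G_2,G_3$. We then put $|\mu|=\mu(G)$. We call $\mu$ \emph{generic} if the three weights are independent; in this case all leading parts are monomials. For each monomial $\mu$, the Jacobian determinant satisfies
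\begin{equation}\label{eq:Jac}
\mu(\Jac(g_1,g_2,g_3))\le\mu(g_1)+\mu(g_2)+\mu(g_3)-|\mu| .
\end{equation}
In particular, $\mu(F)\ge|\mu|$ for every coordinate system $F$.

\section{A family of automorphisms of $\A^3$}\label{Sec:Family}

\subsection{Computation of the dynamical degrees}

\begin{proof}[Proof of Theorem~\ref{Thm:Family}]
Put $f=\tau\circ v\circ\sigma\circ u$. In this proof, degrees are taken for the weights $(1,1,n+a)$. Given a coordinate system $P$, write $\xi=\deg P_1$, $\zeta=\deg P_3$ and $\eta=2\xi+\zeta$. We call $P$ \emph{admissible} if
\[
n\deg P_2<\xi+\zeta\qquad\text{and}\qquad a\xi<(n-b)\eta .
\]
The system $(x,y,z)$ is admissible.

Let $P$ be admissible. Then $\Delta(P)$ has degree $\xi+\zeta$, so the components of $u(P)$ have degrees $(\xi,\ \eta,\ n\eta-\xi)$. The map $\sigma$ does not change these degrees, because $(a-1)\xi+b\eta<n\eta-\xi$. However, $\Delta\circ\sigma=\Delta+x^ay^b$, so the degree of $\Delta$ rises to $a\xi+b\eta$. After applying $v$, the degrees of the components are therefore
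\[
\big(n\xi'-(n\eta-\xi),\ \ \xi',\ \ n\eta-\xi\big),\qquad\text{where }\ \xi'=(a-1)\xi+(n+b)\eta .
\]
Since $c-2\ge n$, the components of $f(P)$ have degrees
\[
(\xi',\ n\eta-\xi,\ \zeta'),\qquad\text{where }\ \zeta'=(c-2)\xi'+e(n\eta-\xi).
\]
Put $\eta'=2\xi'+\zeta'=c\xi'+e(n\eta-\xi)$. We have $n(n\eta-\xi)<n\xi'<\zeta'$ and $a\xi'\le(n-b)c\xi'<(n-b)\eta'$. Hence $f(P)$ is admissible.

The linear map $(\xi,\zeta)\mapsto(\xi',\zeta')$ has positive entries, so the weighted degree of $f^r$ grows like the $r$-th power of its spectral radius. The same then holds for the usual degree. In the variables $(\xi,\eta)$, this linear map has the matrix
\[
\begin{pmatrix}a-1&n+b\\ c(a-1)-e& c(n+b)+en\end{pmatrix},
\]
whose trace is $T$ and whose determinant is $N$.
\end{proof}

\subsection{Counting the dynamical degrees}

\begin{proposition}\label{Prop:Count}
There is $c_1>0$ such that, for large $X$, Theorem~\ref{Thm:Family} gives at least $c_1X^3$ pairs $(T,N)$ where $T\le X$ and $N$ has a prime factor greater than $X$.
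\end{proposition}

\begin{proof}
We use a second moment argument. Write $w(n)=n/\varphi(n)$, and recall that $\sum_{n\le y}w(n)^3\ll y$. Let $0<\gamma<1$ be a small absolute constant, chosen below. Let $D$ be a power of $2$ with $X^{1.1}\le D\le X^{1.4}$, and put
\[
L=\Big\lceil\frac{40D}{\gamma X}\Big\rceil,\qquad E=\Big\lfloor\frac{X}{10L}\Big\rfloor,\qquad \Pi=\frac{D}{\log D}.
\]
For large $X$ we have $L^2=o(X)$ and $4L^2\le D^{2/3}$. The letter $d$ denotes a prime in $(D,2D]$, and $n,n'$ denote integers in $(L,2L]$. There are $\asymp\Pi$ primes $d$. By the Brun--Titchmarsh inequality \cite{MV}, a residue class modulo $l\le D^{2/3}$ contains $O(\Pi/\varphi(l))$ of them.

Given $(d,n)$, write $d=an+b$ with $1\le b<n$, and put $m=n+b$. Call $(d,n)$ \emph{good} if $b\le(1-\gamma)n$. The number of other pairs is $\ll\gamma\Pi\sum_nw(n)\ll\gamma\Pi L$. We fix $\gamma$ so that there are $\gg\Pi L$ good pairs. Define
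\[
S_{d,n}=\{(e,T)\in\ZZ^2\mid 1\le e\le E,\ \ X/2<T\le X,\ \ T\equiv a-1+en \bmod m\}.
\]
This set has $\asymp EX/L$ elements.

Let $(d,n)$ be good and $(e,T)\in S_{d,n}$. As $a\le\gamma X/20$, $en\le X/5$ and $m\le4L$, the integer $c=(T-a+1-en)/m$ is at least $X/(16L)$. Thus $c\ge n+2$ and $(n-b)c\ge\gamma X/16\ge a$. So \eqref{eq:param} holds, and Theorem~\ref{Thm:Family} gives the pair $(T,de)$.

We now bound the overlaps. Let $n\ne n'$, define $a',b',m'$ from $(d,n')$, and put $g=\gcd(m,m')$ and $h=\gcd(g,n-n')$. If $(e,T)\in S_{d,n}\cap S_{d,n'}$, then $g$ divides $a-a'+e(n-n')$. So $e$ lies in one class modulo $g/h$, and for given $e$ the integer $T$ lies in one class modulo $mm'/g$. Since $g\le E$ and $mm'\le X$, we get
\begin{equation}\label{eq:overlap}
\#(S_{d,n}\cap S_{d,n'})\ll EXh/L^2 .
\end{equation}

To average $h$ over $d$, fix a positive divisor $q$ of $n-n'$ and put $t=\gcd(n,n')$. Suppose that $q$ divides $m$ and $m'$. As $\gcd(b,n)=1$, the integer $q$ is prime to $n$, so $qt$ divides $n-n'$ and $qt\le L$. Moreover $b\equiv-n \bmod q$ and $b'\equiv b\bmod qt$. This leaves $O(L^2/(q^2t))$ pairs $(b,b')$. Each of them determines $d$ modulo $nn'/t$, and $\varphi(nn'/t)\ge\varphi(n)\varphi(n')/t$. Hence $q$ divides $h$ for $O(\Pi w(n)w(n')/q^2)$ primes $d$, and
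\[
\sum_d h\ll\Pi\, w(n)w(n')\sum_{q\mid n-n'}\frac1q\le\Pi\, w(n)w(n')w(|n-n'|).
\]
By the inequality of arithmetic and geometric means, the sum of the right-hand side over all $n\neq n'$ is $O(\Pi L^2)$.

Let $\rho(d,e,T)$ be the number of $n$ such that $(d,n)$ is good and $(e,T)\in S_{d,n}$. We have $\sum\rho\asymp\Pi EX$, and \eqref{eq:overlap} now gives $\sum\rho^2\ll\Pi EX$. By the Cauchy--Schwarz inequality, $\rho>0$ for $\gg\Pi EX\gg X^3/\log X$ triples. There are $\gg\log X$ choices for $D$. Finally, distinct triples give distinct pairs $(T,de)$, because $e\le X<d$.
\end{proof}

\section{Leading monomials of tame automorphisms}\label{Sec:Leading}

\subsection{Reductions of tame coordinate systems}
Let $\delta$ be a positive degree function. For a coordinate system $G$, we denote by $\delta_G$ the degree function that is monomial in $G$ with weights $\delta(G_1),\delta(G_2),\delta(G_3)$. Then $\delta\le\delta_G$ on $R$, and $\delta(g)=\delta_G(g)$ whenever the $\delta_G$-leading part of $g$ is a monomial.

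\begin{definition}
A coordinate system $F$ is \emph{non-degenerate} (for $\delta$) if $\delta(F_1)$ and $\delta(F_2)$ are independent. For non-degenerate $F$ and $G$, we write $F\succ G$ if the $\delta_G$-leading parts of $F_1,F_2$ are monomials in $G_1,G_2$, and if $\delta_G(F_3)=\delta(F_3)$. The exponents of the two monomials form the rows of a non-singular matrix $A(F,G)$.
\end{definition}

If $F\succ G$, then $\delta_G(F_i)=\delta(F_i)$ for each $i$, so $\delta_G\le\delta_F$. It follows that $F\succ G\succ H$ implies $F\succ H$ and $A(F,H)=A(F,G)A(G,H)$.

Until the end of \S\ref{Sub:Factor}, $\nu$ denotes a generic degree function that is monomial in a tame coordinate system. Its set of values on $R\setminus\{0\}$ is well-ordered. We need the following part of Kuroda's theorem.

\begin{cited}[{\cite[Theorem 2.1, (SU1)--(SU3) and (P6)]{Ku}}]\label{Thm:Kuroda}
Let $F$ be a tame coordinate system with $\nu(F)>|\nu|$. After permuting the components of $F$, there is $G$ with $\nu(G)<\nu(F)$ and $G_3-F_3\in\kk[G_1,G_2]$, such that one of the following holds:
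\begin{enumerate}
\item[(i)] $G_1=F_1$ and $G_2=F_2$;
\item[(ii)] $G_1=F_1+\alpha F_3^2+\beta F_3$ and $G_2=F_2+\gamma F_3$ with $\alpha,\beta,\gamma\in\kk$, and moreover $\nu(F_1)\le\nu(G_1)$, $\nu(F_2)=\nu(G_2)$ and $2\nu(G_1)=s\nu(G_2)$ for an odd $s\ge3$.
\end{enumerate}
\end{cited}

A \emph{line} is a one-dimensional $\QQ$-subspace $\ell\subset\RR$. Two tame coordinate systems are \emph{$\ell$-adjacent} if they have a common component, in any position, whose degree lies in $\ell$. They are \emph{$\ell$-equivalent} if they are joined by a chain of $\ell$-adjacent systems.

\begin{lemma}\label{Lem:Dichotomy}
Let $F$ be tame with $\nu(F)>|\nu|$. There is a tame $F'$ with $\nu(F')<\nu(F)$ such that one of the following holds:
\begin{enumerate}
\item[(R1)] the degree of one component of $F$ is an $\NN$-linear combination of the degrees of the other two, and these two are components of $F'$;
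\item[(R2)] there is no such linear combination, two components of $F$ have their degrees on a line $\ell'$, and $F'$ is $\ell'$-equivalent to $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If there is a linear combination as in (R1), we get $F'$ by subtracting a monomial in the two other components. Otherwise, take for $F'$ the system $G$ of Theorem~\ref{Thm:Kuroda}.

In case (i), $\nu(F_3)$ is the degree of an element of $\kk[F_1,F_2]$ but does not lie in $\NN\nu(F_1)+\NN\nu(F_2)$. So $\nu(F_1)$ and $\nu(F_2)$ are dependent, and (R2) holds.

In case (ii), let $\ell'$ be the line that contains $\nu(G_1)$ and $\nu(F_2)$. The chain $F$, $(G_1,F_2,F_3)$, $G$ is an $\ell'$-equivalence. If $\nu(F_1)\notin\ell'$, then $\nu(F_1)<\nu(G_1)$. So $\nu(G_1)=\nu(\alpha F_3^2+\beta F_3)$, whence $\nu(F_3)\in\ell'$.
\end{proof}

\subsection{Factorisation of the exponent matrix}\label{Sub:Factor}

\begin{proposition}\label{Prop:Step}
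Let $F$ be tame and non-degenerate for $\nu$, with $\nu(F)>|\nu|$. There is a tame $G$ with $F\succ G$ and $\nu(G)<\nu(F)$, such that the $\nu_G$-leading part of $F_1$ or of $F_2$ is a monomial in $G_1$ alone, and such that $G$ has one of the following types:
\begin{enumerate}
\item[(a)] $\nu(G)=|\nu|$;
\item[(b)] $\nu(G_1)=i\nu(G_2)+j\nu(G_3)$ with integers $i,j\ge1$;
\item[(c)] $i\nu(G_2)=j\nu(G_3)$ with coprime integers $i,j\ge2$.
\end{enumerate}
If $F$ has type {\rm(c)}, then moreover $|\det A(F,G)|\ge2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Dichotomy}, $F$ is $\ell$-equivalent to a system of smaller degree, where $\ell$ is the line through $\nu(F_1)$ or through $\nu(F_2)$. Choose $G$ of minimal degree in the $\ell$-equivalence class of $F$, numbered so that $\nu(G_1)\in\ell$.

We first determine the type of $G$. If $\nu(G)=|\nu|$, then the $\nu(G_i)$ are the three weights of $\nu$ in some order, as $\nu$ is generic. Otherwise Lemma~\ref{Lem:Dichotomy} gives a system of smaller degree, which cannot be $\ell$-equivalent to $G$. In case (R1), the two components that are kept have their degrees outside $\ell$, so $G$ has type (b). In case (R2) we have $\ell'\ne\ell$, so $G$ has type (c). In each case, $\nu(G_2)$ and $\nu(G_3)$ lie outside $\ell$.

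We denote $\nu_G$-leading parts by a bar, and claim the following.

\smallskip
\emph{If $H$ is a coordinate system and $\bar H_1$ is a monomial in $G_1$, then each of $\bar H_2,\bar H_3$ is a monomial in $G_1,G_2$ or a monomial in $G_1,G_3$.}
\smallskip

By symmetry it suffices to treat $\bar H_2$. The leading part of $\partial/\partial H_3$ is a non-zero locally nilpotent derivation that kills $\bar H_1$ and $\bar H_2$, and its kernel $B$ is factorially closed (see \cite[Chapter 1]{Fr}). Thus $B$ contains $G_1$ and every factor of $\bar H_2$, and it cannot contain both $G_2$ and $G_3$. It remains to see that $\bar H_2$ is a monomial. In type (a) this is automatic. In the other types, a homogeneous polynomial that is not a monomial has a factor
\[
G_1-\alpha G_2^iG_3^j\quad\text{in type (b)},\qquad G_2^i-\alpha G_3^j\quad\text{in type (c)},
\]
with $\alpha\in\kk^*$. If the first lies in $B$, then so do $G_2^iG_3^j$, $G_2$ and $G_3$, which is excluded. If the second lies in $B$, then a general orbit of the associated additive group action is a non-constant polynomial curve inside a curve $\{G_1=\beta,\ G_2^i-\alpha G_3^j=\gamma\}$ with $\gamma\neq0$. This is impossible, as the latter curve has genus $(i-1)(j-1)/2>0$. The claim is proven.

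In the situation of the claim, $\nu$ and $\nu_G$ agree on the components of $H$. Hence every component with degree in $\ell$ has a monomial in $G_1$ as leading part. We can therefore apply the claim successively along a chain of $\ell$-adjacent systems from $G$ to $F$. It follows that each $\bar F_k$ is a monomial in $G_1,G_2$ or in $G_1,G_3$, and that one of $\bar F_1,\bar F_2$ is a monomial in $G_1$. After exchanging $G_2$ and $G_3$ if needed, we get $F\succ G$.

Suppose finally that $F$ has type (c), say $i'\nu(F_2)=j'\nu(F_3)$. Then (R1) is impossible for $F$, so the line $\ell$ given by Lemma~\ref{Lem:Dichotomy} contains $\nu(F_2)$ and $\nu(F_3)$. Both $\bar F_2$ and $\bar F_3$ are thus monomials in $G_1$, and the exponent of $\bar F_2$ is divisible by $j'\ge2$.
\end{proof}

We call a $2\times2$ matrix \emph{elementary} if it is non-singular, has its entries in $\NN$, and has a zero entry.

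\begin{corollary}\label{Cor:Factor}
Let $Y$ be a tame coordinate system in which $\nu$ is monomial. Let $F$ be tame, and suppose that the leading monomials of $F_1,F_2$ only involve $Y_1,Y_2$ and have a non-singular exponent matrix $M$. Then $M$ is a product of elementary matrices.
\end{corollary}

\begin{proof}
Finitely many applications of Proposition~\ref{Prop:Step} give $F\succ G$, where $G$ has type (a) and $A(F,G)$ is a product of elementary matrices. The numbers $\nu(G_1),\nu(G_2)$ are two of the weights of $\nu$, and they span the same $\QQ$-vector space as $\nu(F_1),\nu(F_2)$. So they are $\nu(Y_1),\nu(Y_2)$ in some order, and $M$ is $A(F,G)$ times a permutation matrix.
\end{proof}

\begin{lemma}\label{Lem:Matrix}
If $M$ is a product of elementary matrices and $\det M>0$, then $\det M$ is a product of two positive integers that are at most the spectral radius of $M$.
\end{lemma}

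\begin{proof}
Each elementary matrix is entrywise at least a diagonal or antidiagonal matrix over $\NN$ with the same determinant. The product of these smaller matrices has positive determinant, so it is diagonal. Its diagonal entries are at most those of $M$, which are at most the spectral radius of $M$.
\end{proof}

\subsection{Majorants of a degree function}
Let $\delta$ be a positive degree function.

\begin{definition}
Let $G$ be non-degenerate for $\delta$. A \emph{majorant} of $\delta$ in $G$ is a generic degree function $\mu$ that is monomial in $G$, with
\[
\mu(G_1)=\delta(G_1),\qquad\mu(G_2)=\delta(G_2),\qquad\mu(G_3)>\delta(G_3).
\]
We have $\delta\le\mu$ on $R$. A non-zero $g\in R$ is \emph{$\mu$-exact} if $\mu(g)=\delta(g)$. This happens if and only if the $\mu$-leading monomial of $g$ does not involve $G_3$.
\end{definition}

If $F\succ G$, then $F_1$ and $F_2$ are $\mu$-exact as soon as $\mu(G_3)$ is close enough to $\delta(G_3)$. The next lemma shows that a majorant for which $F_1$ and $F_2$ are exact is determined by the single number $|\mu|$.

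\begin{lemma}\label{Lem:Majorant}
Let $\mu$ be a majorant of $\delta$ in $G$. Let $F$ be non-degenerate, with $F_1,F_2$ both $\mu$-exact, and let $A$ be the exponent matrix of their leading monomials. Put $\partial=\partial/\partial F_3$ and $\theta=\delta(F_1)+\delta(F_2)$. For each $g\in R\setminus\{0\}$ the following hold:
\begin{enumerate}
\item $\mu(g)=\max_{k\ge0}\big(\delta(\partial^kg)+k(|\mu|-\theta)\big)$;
\item if $G_3$ has exponent $c$ in the leading monomial of $g$, then $c\,|\det A|\le\deg_{F_3}g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The derivation $\partial$ is a constant multiple of $\Jac(F_1,F_2,\cdot)$, so \eqref{eq:Jac} gives $\mu(\partial g)\le\mu(g)+\theta-|\mu|$. As $\delta\le\mu$, each term of the maximum is at most $\mu(g)$. Let $c$ be as in (2). If $c\ge1$, the leading monomials of $F_1,F_2,g$ have a non-zero Jacobian. So $\mu(\partial g)=\mu(g)+\theta-|\mu|$, and $G_3$ has exponent $c-1$ in the leading monomial of $\partial g$. By induction, $\partial^cg$ is $\mu$-exact and the term with $k=c$ equals $\mu(g)$.

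(2): We may assume $c\geq 1$. The numbers $\mu(F_1),\mu(F_2),\mu(g)$ are then independent, so they generate the value group of $\kk(F_1,F_2,g)$. This group has index $c|\det A|$ in the value group of $\kk(x,y,z)$. The index is at most the degree of the field extension, which is $\deg_{F_3}g$.
\end{proof}

\begin{corollary}\label{Cor:Index}
Suppose that $F\succ G$, that $G$ has type {\rm(b)} or {\rm(c)} for $\delta$ with integers $i,j$, and that $\delta_G(g)>\delta(g)$. Then $j\,|\det A(F,G)|\le\deg_{F_3}g$.
\end{corollary}

\begin{proof}
The $\delta_G$-leading part of $g$ has at least two monomials, and their exponents in $G_3$ differ by a non-zero multiple of $j$. So $c\ge j$ in Lemma~\ref{Lem:Majorant}(2), when $\mu(G_3)$ is close to $\delta(G_3)$.
\end{proof}

\section{Dynamical degrees of tame automorphisms}\label{Sec:Dyn}

\subsection{The invariant degree function}
We write $\lambda_1,\lambda_2$ for the first two dynamical degrees of a rational map. They are birational invariants. For $f\in\Aut(\A^3)$ we have $\lambda_1(f)=\lambda(f)$ and $\lambda_2(f)=\lambda(f^{-1})\le\lambda(f)^2$.

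\begin{cited}[{\cite[Theorem 1]{DF}}]\label{Thm:DF}
Let $\Phi$ be a dominant rational self-map of a normal projective variety of dimension $d$ in characteristic zero, and let $\omega$ be an ample class. If $\lambda_2(\Phi)<\lambda_1(\Phi)^2$, then $((\Phi^r)^*\omega\cdot\omega^{d-1})/\lambda_1(\Phi)^r$ has a positive finite limit.
\end{cited}

Dang and Favre obtain an invariant valuation under the same hypothesis. We derive the version that we need from the above statement.

\begin{lemma}\label{Lem:Limit}
Let $f\in\Aut(\A^3)$ and $\lambda=\lambda(f)$, and suppose that $\lambda(f^{-1})<\lambda^2$. For each monomial degree function $\nu$ and each $g\in R\setminus\{0\}$, the limit
\[
\nu^\infty(g)=\lim_{r\to\infty}\lambda^{-r}\nu(g\circ f^r)
\]
exists, locally uniformly in the weights of $\nu$. It defines a non-trivial degree function with $\nu^\infty(g)\ge0$ and $\nu^\infty(g\circ f)=\lambda\nu^\infty(g)$.
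\end{lemma}

\begin{proof}
After a change of coordinates, $\nu$ is monomial in $(x,y,z)$. Suppose first that its weights $w_1,w_2,w_3$ are integers. Put $q=xyz\,g$ and consider the automorphism $\Phi=(f,\ t+q\circ f-q)$ of $\A^4$. It is conjugate to $f\times\mathrm{id}$, so $\lambda_1(\Phi)=\lambda$ and $\lambda_2(\Phi)=\max(\lambda,\lambda_2(f))<\lambda^2$.

Give $t$ the weight $w_4=1$. On $\mathbb P(1,w_1,\dots,w_4)$, the intersection number in Theorem~\ref{Thm:DF} is a fixed multiple of $\max_i\nu((\Phi^r)_i)/w_i$. As $\Phi^r=(f^r,\ t+q\circ f^r-q)$, this maximum equals $\nu(q\circ f^r)$ for large $r$. So $\nu^\infty(xyz\,g)$ exists and is positive. Subtracting the case $g=1$, we find that $\nu^\infty(g)$ exists.

Rational weights follow by scaling. Multiplying the weights by factors in $[1,1+\varepsilon]$ multiplies all degrees by factors in $[1,1+\varepsilon]$. This gives the case of real weights and the uniformity. The other assertions are clear.
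\end{proof}

Until Proposition~\ref{Prop:Normal} we assume the following.

\smallskip
\begin{itemize}
\item[$(*)$] The automorphism $f$ is tame, $\lambda=\lambda(f)$ is a quadratic integer of trace $T$ and norm $N\ge2$, and $\lambda(f^{-1})<\lambda^2$.
\end{itemize}
\smallskip

\noindent We put $\delta=\deg^\infty$.

\begin{lemma}\label{Lem:Delta}
The following hold.
\begin{enumerate}
\item The degree function $\delta$ is positive, its residue field is $\kk$, and its values lie in $\QQ(\lambda)\delta(x)$.
\item Let $\nu_r$ be degree functions that converge pointwise to $\delta$, and let $V\subset R$ be a finite-dimensional subspace. For large $r$, all $g,h\in V$ satisfy
\[
\nu_r(g)\le\nu_r(h)\iff\delta(g)\le\delta(h).
\]
In particular, a given rational linear relation between the $\delta$-degrees of given polynomials also holds for $\nu_r$ when $r$ is large.
\item There are generic degree functions $\nu_r$, each monomial in a tame coordinate system, that converge pointwise to $\delta$ and satisfy $|\nu_r|\to0$, with the following property: if $\delta(g),\delta(h)$ are independent, then so are $\nu_r(g),\nu_r(h)$ for large $r$.
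\end{enumerate}
\end{lemma}

\begin{proof}
(1): The value group $\Gamma\ne0$ satisfies $\lambda\Gamma=\Gamma$. By Abhyankar's theorem \cite{Ab}, the rational rank of $\Gamma$ plus the transcendence degree of the residue field is at most $3$, and $\Gamma$ is finitely generated if equality holds. As $\Gamma\otimes\QQ$ is a $\QQ(\lambda)$-vector space, the rank is $2$. As $\lambda$ is not a unit, $\Gamma$ is not finitely generated. Hence the residue field is $\kk$. If $g\in R$ and $\delta(g)=0$, then $\delta(g-\alpha)<0$ for some $\alpha\in\kk$, so $g=\alpha$. Note that this proof applies to every $\nu^\infty$.

(2): By (1), $V$ has a basis whose elements have distinct $\delta$-degrees. For large $r$, their $\nu_r$-degrees are distinct and in the same order. Both degrees of an element of $V$ are then those of the highest basis element occurring in it. For the last assertion, write the relation as an equality between the degrees of two products.

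(3): Two coordinate systems that differ in one component have a common monomial degree function, obtained by giving this component a large weight. As $f$ is tame, there is thus a path $(\mu_s)_{s\in[0,1]}$ from $\mu_0=\deg$ to $\mu_1=\deg(\,\cdot\circ f)$, made of finitely many segments of weights in tame coordinate systems. For each $g\neq 0$, the function $s\mapsto\mu_s^\infty(g)/\mu_s^\infty(x)$ is continuous with values in $\QQ(\lambda)$, hence constant. So $\mu_s^\infty=c(s)\delta$ for a continuous positive function $c$.

By (2), the integers $d_r=\deg(x\circ f^r)$ satisfy $d_{r+2}=Td_{r+1}-Nd_r$ for large $r$. Since $t^2-Tt+N$ has no rational root, we get $d_{r+1}/d_r\ne d_{r+2}/d_{r+1}$. These are the values at $s=0$ and $s=1$ of the continuous function $\mu_s(x\circ f^{r+1})/\mu_s(x\circ f^r)$, which is therefore irrational at some $s_r$. Put
\[
\nu_r(g)=c(s_r)^{-1}\lambda^{-r}\mu_{s_r}(g\circ f^r).
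\]
Then $\nu_r$ is monomial in a tame coordinate system, $|\nu_r|\to0$, and $\nu_r\to\delta$ by the uniformity in Lemma~\ref{Lem:Limit}. Moreover $\nu_r(x)$ and $\nu_r(x\circ f)$ are independent.

We make $\nu_r$ generic by multiplying its weights by factors in $[1,1+1/r]$. If these are close enough to $1$, the new leading monomials of $x$ and $x\circ f$ occur in the old leading parts, so their exponent vectors are not proportional. Hence $\nu_r(x)$ and $\nu_r(x\circ f)$ remain independent. Any independent pair $\delta(g),\delta(h)$ is obtained from $\delta(x),\delta(x\circ f)$ by a matrix in $\mathrm{GL}_2(\QQ)$, and we conclude by (2).
\end{proof}

\subsection{A normal form}
We fix a sequence $\nu_r$ as in Lemma~\ref{Lem:Delta}(3).

\begin{lemma}\label{Lem:Bounds}
Let $F$ be non-degenerate for $\delta$. The following hold for $\delta$, and also, with the same constants, for $\nu_r$ in place of $\delta$ when $r$ is large.
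\begin{enumerate}
\item For each $g\in R\setminus\{0\}$ there is $\varepsilon>0$ with this property: if $\mu$ is a majorant with $|\mu|<\varepsilon$ and $F_1,F_2$ are $\mu$-exact, then $g$ is $\mu$-exact.
\item For each $\varepsilon>0$ there is $C$ with this property: if $F\succ G$, where $G$ has type {\rm(b)} or {\rm(c)} and $\delta(G)\ge\varepsilon$, then $j\,|\det A(F,G)|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let $\partial$ and $\theta$ be as in Lemma~\ref{Lem:Majorant}. Applying \eqref{eq:Jac} to $\nu_r$ and passing to the limit, we get $\delta(\partial h/h)\le\theta$ for all non-zero polynomials $h$, and hence for all non-zero rational functions. This inequality is in fact strict. Indeed, by Lemma~\ref{Lem:Delta}(1) there are integers $m\ge1,a,b$ and $\alpha\in\kk^*$ such that $q=h^mF_1^aF_2^b$ satisfies $\delta(q-\alpha)<0=\delta(q)$, and we have $m\,\partial h/h=\partial(q-\alpha)/q$.

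So there is $\varepsilon>0$ with $\delta(\partial^kg)+k(\varepsilon-\theta)<\delta(g)$ for all $k\ge1$. As $\partial^kg=0$ for large $k$, these are finitely many strict inequalities, and they also hold for $\nu_r$ when $r$ is large. Now apply Lemma~\ref{Lem:Majorant}(1).

(2): For large $s$, the coordinate system $Y=f^{-s}$ satisfies $\delta(Y)<\varepsilon$. Since $\delta_G(Y)\ge\delta(G)\ge\varepsilon$ by \eqref{eq:Jac}, some component satisfies $\delta_G(Y_k)>\delta(Y_k)$. By Corollary~\ref{Cor:Index} we can take $C=\max_k\deg_{F_3}Y_k$. The same argument applies to $\nu_r$ once $\nu_r(Y)<\varepsilon$.
\end{proof}

\begin{lemma}\label{Lem:DeltaStep}
If $F$ is tame and non-degenerate for $\delta$, then the conclusion of Proposition~\ref{Prop:Step} holds for $\delta$, with $G$ of type {\rm(b)} or {\rm(c)}.
\end{lemma}

\begin{proof}
For large $r$, Proposition~\ref{Prop:Step} applies to $F$ and $\nu_r$, and gives a system $G$ depending on $r$. Passing to a subsequence, we may assume that the leading part of $F_k$ is a monomial in $G_1$, for a fixed $k\in\{1,2\}$. We show that, along a further subsequence, the polynomials $G_1,G_2,G_3$ have bounded degree.

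Choose $\varepsilon$ as in Lemma~\ref{Lem:Bounds}(1) for both $F_k\circ f$ and $F_k\circ f^{-1}$. Suppose that $r$ is large and $\nu_r(G)<\varepsilon$. These two polynomials are then exact for a majorant of $\nu_r$ in $G$, so their degrees lie in $\NN\nu_r(G_1)+\NN\nu_r(G_2)$. By Lemma~\ref{Lem:Delta}(2),
\[
\nu_r(F_k\circ f)+N\nu_r(F_k\circ f^{-1})=T\nu_r(F_k)\in\NN\nu_r(G_1).
\]
Hence $\nu_r(F_k\circ f)\in\NN\nu_r(G_1)$. This contradicts the independence of $\nu_r(F_k\circ f)$ and $\nu_r(F_k)$. So $\nu_r(G)\ge\varepsilon$ for large $r$. In particular $G$ does not have type (a), and $j|\det A(F,G)|$ is bounded by Lemma~\ref{Lem:Bounds}(2).

The rows of $A=A(F,G)$ are $(a,0)$ and $(b,c)$ in some order, with $ac$ bounded. So $\nu_r(G_1)=\nu_r(F_k)/a$ is bounded away from $0$, and $b$ is bounded too. We may thus assume that $A$, $j$ and the type of $G$ are constant. Then $\nu_r(G_1)$ and $\nu_r(G_2)$ converge to the entries of the column $A^{-1}(\delta(F_1),\delta(F_2))^{\mathsf T}$, which are independent and hence non-zero. As $\nu_r(G)<\nu_r(F)$, the integer $i$ is bounded, and we may assume that it is constant. The relation (b) or (c) now shows that $\nu_r(G_3)$ also has a non-zero limit.

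The three weights of $(\nu_r)_G$ are thus bounded away from $0$, while $(\nu_r)_G(F)=\nu_r(F)$ is bounded. So the components of $F$ have bounded degree as polynomials in $G$. Since $\deg(\psi^{-1})\le\deg(\psi)^2$ for $\psi\in\Aut(\A^3)$ \cite[Theorem 1.5]{BCW}, the components of $G$ have bounded degree.

Apart from non-degeneracy, each property of $G$ in Proposition~\ref{Prop:Step} is a comparison between degrees of monomials of bounded degree in the components of $F$ and $G$. These monomials lie in a fixed finite-dimensional space. By Lemma~\ref{Lem:Delta}(2), the comparisons hold for $\delta$ when $r$ is large. Finally, $G$ is non-degenerate for $\delta$ because $F$ is.
\end{proof}

\begin{proposition}\label{Prop:Normal}
Under assumption $(*)$, there are a tame coordinate system $G$ and a majorant $\mu$ of $\delta$ in $G$ with the following properties.
\begin{enumerate}
\item The polynomials $G_1\circ f^r$ and $G_2\circ f^r$ are $\mu$-exact for all $r\ge0$.
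\item For each $g\in R\setminus\{0\}$, the polynomial $g\circ f^r$ is $\mu$-exact for large $r$.
\item The exponent matrix $M$ of the leading monomials of $G_1\circ f$ and $G_2\circ f$ is a product of elementary matrices. It has the eigenvector $(\delta(G_1),\delta(G_2))^{\mathsf T}$ with eigenvalue $\lambda$. Its spectral radius is $\lambda$ and its determinant is $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
There is a tame non-degenerate system $F$. Otherwise, the three degrees of each tame system would lie on a line. This line would not change under a move of one component, which contradicts the independence of $\delta(x)$ and $\delta(x\circ f)$.

Lemma~\ref{Lem:DeltaStep} gives tame systems $F=G^0\succ G^1\succ\cdots$ with $\delta(G^s)$ strictly decreasing. We claim that $\delta(G^s)\to0$. Suppose not. By Lemma~\ref{Lem:Bounds}(2), the integers $j$ attached to the $G^s$ are bounded, and so are the determinants of the $A(F,G^s)$. For large $s$, the matrix $A(G^s,G^{s+1})$ thus has determinant $\pm1$. Hence $G^s$ has type (b), and the pair $\{\delta(G_1^{s+1}),\delta(G_2^{s+1})\}$ is obtained from $\{\delta(G_1^s),\delta(G_2^s)\}$ by subtracting one number from the other some number of times, possibly zero.

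If there are infinitely many subtractions, then both numbers tend to $0$, as this is the Euclidean algorithm on two independent positive numbers. Since $\delta(G_3^s)<\delta(G_1^s)$ in type (b), we get $\delta(G^s)\to0$, contrary to our assumption. If there are finitely many, then the pair is eventually constant, and relation (b) leaves finitely many values for $\delta(G_3^s)$. This contradicts the strict decrease, and the claim follows.

Choose $\varepsilon$ as in Lemma~\ref{Lem:Bounds}(1) for $F_1\circ f$ and $F_2\circ f$, and take $G=G^s$ with $\delta(G)<\varepsilon$. Let $\mu$ be a majorant in $G$ with $|\mu|<\varepsilon$ for which $F_1,F_2$ are exact. Then $F_1\circ f$ and $F_2\circ f$ are $\mu$-exact. For $r\ge0$, the degree function $\mu_r=\lambda^{-r}\mu(\,\cdot\circ f^r)$ is a majorant of $\delta$ in $G\circ f^{-r}$, with $|\mu_r|=\lambda^{-r}|\mu|$. The polynomials $F_1,F_2$ are exact for both $\mu$ and $\mu_1$, so Lemma~\ref{Lem:Majorant}(1) gives $\mu_1\le\mu$. Composing with powers of $f$, we obtain
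\[
\mu\ge\mu_1\ge\mu_2\ge\dots\ge\delta .
\]
This proves (1). It also shows that $F_1,F_2$ are $\mu_r$-exact for all $r$, so (2) follows from Lemma~\ref{Lem:Bounds}(1).

The equalities $\delta(G_k\circ f)=\lambda\delta(G_k)$ give the eigenvector of $M$. As this vector is positive, $\lambda$ is the spectral radius. As $\lambda$ is irrational, the characteristic polynomial of $M$ is $t^2-Tt+N$. The factorisation follows from Corollary~\ref{Cor:Factor}, applied to $\mu$ and the tame system $G\circ f$.
\end{proof}

In the case of interest, the last condition in $(*)$ is automatic.

\begin{corollary}\label{Cor:Nonres}
Let $f$ be a tame automorphism such that $\lambda=\lambda(f)$ is a quadratic integer with $\lambda'>1$. Then $f$ satisfies $(*)$.
\end{corollary}

\begin{proof}
The norm satisfies $N>\lambda>1$. Suppose that $\lambda(f^{-1})=\lambda^2$. This is a quadratic integer of norm $N^2$, and $\lambda(f)<\lambda(f^{-1})^2$. So $f^{-1}$ satisfies $(*)$, and Proposition~\ref{Prop:Normal} gives $G$, $\mu$ and $M$ for $f^{-1}$. We apply Lemma~\ref{Lem:Majorant}(2) to $F=G\circ f^{-r}$ and $g=G_3$. The exponent matrix is $M^r$, so
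\[
N^{2r}\le\deg_{F_3}G_3\le\deg(G\circ f^r\circ G^{-1}).
\]
Hence $N^2\le\lambda$, a contradiction.
\end{proof}

\subsection{The proofs of Theorems~\ref{Thm:Main} and~\ref{Thm:Tame}}

\begin{proof}[Proof of Theorem~\ref{Thm:Tame}]
If $\lambda'<1$, then $N<\lambda$ and we write $N=N\cdot1$. If $\lambda'>1$, then Corollary~\ref{Cor:Nonres} allows us to use Proposition~\ref{Prop:Normal}(3), and Lemma~\ref{Lem:Matrix} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
(1): Let $(T,N)$ be one of the pairs of Proposition~\ref{Prop:Count}. The roots of $t^2-Tt+N$ are positive and at most $X$. They are not integers, since $N$ has a prime factor greater than $X$. So the larger root lies in $\mathcal Q(X)$ and determines the pair. It is the dynamical degree of an automorphism by Theorem~\ref{Thm:Family}, and of no tame one by Theorem~\ref{Thm:Tame}.

(2): The trace is at most $2X$, and by Theorem~\ref{Thm:Tame} the norm is a product of two positive integers that are at most $X$. Counting such products is the multiplication table problem of Erd\H{o}s. By Ford \cite{Fo}, their number has order
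\[
\frac{X^2}{(\log X)^{\kappa}(\log\log X)^{3/2}},\qquad\text{where }\ \kappa=1-\frac{1+\log\log2}{\log2}=0.086\ldots\qedhere
\]
\end{proof}

\subsection{Conjugacy in the Cremona group}
The proof of Theorem~\ref{Thm:Bir} uses the value group of $\delta$. The next lemma shows that this group is a birational invariant, up to scaling.

\begin{lemma}\label{Lem:Unique}
Let $f$ satisfy $(*)$. If $\delta'$ is a non-trivial degree function with $\delta'(g\circ f)=\lambda\delta'(g)$ for all $g$, then $\delta'$ is a positive multiple of $\delta$.
\end{lemma}

\begin{proof}
Take $G$, $\mu$ and $M$ as in Proposition~\ref{Prop:Normal}, and put $c=\max_k\delta'(G_k)/\mu(G_k)$. If $c\le0$, then $\delta'\le0$ on $R$ and $\{\delta'<0\}$ is a non-zero ideal. As this ideal is finitely generated, $\delta'$ is bounded away from $0$ on it. This is impossible, since $\delta'(g\circ f^{-r})=\lambda^{-r}\delta'(g)$. So $c>0$ and $\delta'\le c\mu$.

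Applying this inequality to $g\circ f^r$ for large $r$, we find $\delta'\le c\delta$ on $R$. As $\delta(G_3)<\mu(G_3)$, the maximum that defines $c$ is attained at $G_1$ or $G_2$, say at $G_1$. Then $\delta'(G_1\circ f)=c\mu(G_1\circ f)$, so $\delta'$ and $c\mu$ agree on the leading monomial of $G_1\circ f$. This monomial involves $G_2$, because $M$ has irrational eigenvalues. Hence $\delta'(G_2)=c\mu(G_2)$. It follows that $\delta'=c\delta$ on all $\mu$-exact polynomials, and thus on $R$ by Proposition~\ref{Prop:Normal}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Bir}]
Put $\lambda=\lambda(f)$. As $1<\lambda<p$, we have $\lambda'>1$, and the trace $T=\lambda+p/\lambda$ satisfies $0<T<p+1$. So $p$ does not divide $T$.

Suppose that $h=\psi\circ f^m\circ\psi^{-1}$ is tame, where $\psi\in\Bir(\A^3)$. We may assume $m\ge1$. By Corollary~\ref{Cor:Nonres}, $h$ satisfies $(*)$. Let $\delta$, $G$ and $M$ be attached to $h$ by Proposition~\ref{Prop:Normal}, and put
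\[
S_0=\NN\delta(G_1)+\NN\delta(G_2),\qquad\Lambda=\ZZ\delta(G_1)+\ZZ\delta(G_2).
\]
The value group of $\delta$ is $\Gamma=\bigcup_{r\ge0}\lambda^{-mr}\Lambda$.

We first show that $\lambda\Lambda\subset\Lambda$. From $\lambda(h^{-1})<\lambda(h)^2$ we get $\lambda(f^{-1})<\lambda^2$. So Lemma~\ref{Lem:Limit} gives a degree function for $f$, whose value group is stable under $\lambda$. Transported by $\psi$, it is a multiple of $\delta$, by Lemma~\ref{Lem:Unique}. Hence $\lambda\Gamma=\Gamma$. For a prime $q\ne p$ we have $\Lambda\otimes\ZZ_q=\Gamma\otimes\ZZ_q$, which is stable under $\lambda$. Over $\ZZ_p$, the polynomial $t^2-Tt+p$ has one root that is a unit and one root of valuation $1$. So $\ZZ[\lambda^m]\otimes\ZZ_p$ and $\ZZ[\lambda]\otimes\ZZ_p$ are both equal to $\ZZ_p\times\ZZ_p$. This proves $\lambda\Lambda\subset\Lambda$. It also shows that $\lambda^{-m}\Lambda/\Lambda$ is cyclic of order $p^m$. The only groups between $\Lambda$ and $\lambda^{-m}\Lambda$ are therefore the $\lambda^{-i}\Lambda$.

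The matrix $M$ is a product of elementary matrices. Using
\[
\begin{pmatrix}a&0\\b&c\end{pmatrix}=\begin{pmatrix}a&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\begin{pmatrix}1&0\\0&c\end{pmatrix},
\]
we may assume that each factor has determinant $\pm1$ or $\pm p$. The factorisation gives a chain of monoids $S_0\subset S_1\subset\dots\subset\lambda^{-m}S_0$. Each is generated by two independent positive numbers, and each inclusion is given by one of the factors. For $0\le i<m$, let $P_i\subset P_i'$ be the step at which the generated group passes from $\lambda^{-i}\Lambda$ to $\lambda^{-i-1}\Lambda$. Put $P_m=\lambda^{-m}P_0$, so that $P_i'\subset P_{i+1}$ for $0\le i<m$.

Each monoid $B_i=\lambda^iP_i$ is generated by a basis of $\Lambda$ made of positive numbers, and $B_m=B_0$. We claim that the $B_i$ are totally ordered by inclusion. Their cones in $\Lambda\otimes\RR$ lie in the half-plane where the linear extension of $\Lambda\subset\RR$ is positive. They are stable under $\lambda^m$, because $P_i\subset\lambda^{-m}S_0\subset\lambda^{-m}P_i$ for $i<m$. So they all contain the dominant eigenray of $\lambda^m$ in this half-plane. This ray is irrational, hence interior to each cone. Since two edges of the Farey tessellation do not cross, two unimodular cones in an open half-plane are nested as soon as their interiors meet. This proves the claim.

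Choose $i<m$ such that $B_i$ is the largest. Then
\[
P_i\subset P_i'\subset P_{i+1}\subset\lambda^{-1}P_i ,
\]
and $P_i'$ and $\lambda^{-1}P_i$ generate the same group. So the matrix of multiplication by $\lambda$, in the basis that generates $P_i$, is the product of an elementary matrix and a matrix over $\NN$ of determinant $\pm1$. The latter is itself a product of elementary matrices. Lemma~\ref{Lem:Matrix} now writes $p$ as a product of two integers that are at most $\lambda$, which contradicts $p>\lambda$.
\end{proof}

\end{document}
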